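# The gap between exponential and factorial growth for oligomorphic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_n$ be the number of orbits of an oligomorphic permutation group on $n$-element sets. We prove that either $f_n\le\beta^n$ for some $\beta$, or $f_n\ge(\kappa n/\log^2n)^n$ for some $\kappa>0$ and all large $n$. The first case occurs exactly when the associated structure is monadically NIP, as conjectured by Braunfeld and Laskowski. The second bound is attained, up to the constant $\kappa$, by the species of partial rectangles. We also prove that $\lim f_n^{1/n}$ always exists. Finally, every closed group of at most exponential growth is the automorphism group of a finitely bounded homogeneous structure and has only finitely many closed overgroups.

## 1. Introduction

A permutation group $G$ on a countably infinite set $\Omega$ is *oligomorphic* if it has finitely many orbits on each $\Omega^n$. Let $f_n(G)$ be its number of orbits on $n$-subsets. In the language of Maia and Méndez [MM], this counts the unlabelled structures of the species $F_G$.

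Maia and Méndez showed that the product action of groups corresponds to their modified arithmetic product of species. For $\mathrm{Sym}(\omega)\times\mathrm{Sym}(\omega)$ acting on $\omega\times\omega$, one obtains the species of *partial rectangles*. Its unlabelled count $\rho_n$ is the number of bipartite graphs with distinguished sides, $n$ edges and no isolated vertices. We show that, up to an exponential factor, this is the slowest superexponential growth that an oligomorphic group can have.

Regard $\Omega$ as an $\omega$-categorical structure with one relation for each orbit on tuples. Call $G$ *monadically NIP* if no expansion of a model of its theory by unary predicates has the independence property.

### Previous results

* Polynomial growth was analysed by Falque and Thiéry [FT], and subexponential growth by Simon [S2] and Braunfeld [Br]. Using Lachlan's classification [L], Braunfeld proved that a *stable* structure has either subexponential growth or eventually $f_n>\lfloor n/4\rfloor!$.
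* Braunfeld and Laskowski [BL1] proved that if $G$ is not monadically NIP, then eventually $f_n\ge\lfloor n/k\rfloor!$ for some $k$. They conjectured that monadic NIP implies an exponential upper bound ([BL1, Conjecture 1]; see also [Br]), extending a question of Macpherson [M, Question 2.2.7]. This is still listed as a conjecture in October 2026 [BG].
* Bodor [Bo], building on [S2], classified the groups whose growth is not bounded below by $2^n/p(n)$ for any polynomial $p$. For this class he proved that $\lim f_n^{1/n}$ exists, that the structures are interdefinable with finitely bounded homogeneous ones, and that they satisfy Thomas's conjecture [T] on finiteness of the number of reducts. The class excludes even the dense local order and the usual tree-like structures.

### New results

**Theorem A.** *Let $G$ be oligomorphic.*

1. *If $G$ is monadically NIP, then $f_n(G)\le\beta^n$ for some $\beta$.*
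2. *Otherwise, $f_n(G)\ge(\kappa n/\log^2n)^n$ for some $\kappa>0$ and all large $n$.*

*Moreover $\rho_n=(n/\log^2n)^ne^{O(n)}$, so (2) is optimal apart from the constant.*

The substance is (1). Part (2) is a short sharpening of the counting in [Br, BL1]. The next theorem answers one of Cameron's smoothness questions [C2].

**Theorem B.** *For every oligomorphic group $G$, the limit $\lim f_n(G)^{1/n}$ exists in $[1,\infty]$.*

A structure in a finite relational language is *finitely bounded* if its finite substructures are described by finitely many forbidden substructures.

**Theorem C.** *Let $G$ be a closed oligomorphic group of at most exponential growth. Then $G$ is the automorphism group of a finitely bounded homogeneous structure, and $G$ has only finitely many closed overgroups in $\mathrm{Sym}(\Omega)$.*

In particular there are only countably many such groups up to permutation isomorphism, and the limit in Theorem B takes only countably many values. The conjecture in [BL1] has a further clause about well-quasi-ordering, which we do not address.

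The main step is to show that every large finite set contains boundedly many points over which the whole structure splits into independent parts (§3). We start from Shelah's decomposition over a model [Sh, BL1] and reduce its base to fifteen points. Separators were obtained from monadic NIP in a different setting by Duron, Mählmann and Toruńczyk [DMT].

## 2. Preliminaries

Taking the closure does not change orbits, so all groups $G$ are assumed closed. Let $\mathbb U\succ\Omega$ be a monster model. Juxtaposition of sets denotes union. Finite sets are treated as tuples, with a fixed enumeration, when we speak of their types.

### Strong types

For finite $d$, let $G_d$ be the pointwise stabilizer, and let $G_d^\circ$ be the intersection of its open subgroups of finite index. Write $x\equiv_d y$ for equality of types. Write $x\approx_d y$ if $x,y$ lie in the same $G_d^\circ$-orbit; these orbits are the *strong types* over $d$. We use the following standard consequences of $\omega$-categoricity.

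* A relation invariant over a finite set $d$ is $d$-definable.
* On $n$-tuples, $\approx_d$ is the finest $d$-definable equivalence relation with finitely many classes. It is implied by equality of types over any model containing $d$.
* $G_d^\circ$ consists of the elements of $G_d$ fixing every strong type. It is normal in $G_d$ and has no proper open subgroup of finite index. If $d\subseteq d'$, then $G_{d'}^\circ\le G_d^\circ$.

If $g$ preserves $X\subseteq\Omega$, let $g^X$ act as $g$ on $X$ and trivially elsewhere. The map $g\mapsto g^X$ is a continuous homomorphism, so the last fact gives:

**(2.1)** If $G_d^\circ$ preserves $X$ and $g^X\in G_{d'}$ for all $g\in G_d^\circ$, then all these $g^X$ lie in $G_{d'}^\circ$.

We also need a form of Ramsey's theorem.

**(2.2)** Given $l,n$, every sufficiently long sequence of $l$-tuples has a subsequence of length $n$ that extends to a $\mathbb Q$-indexed indiscernible sequence in $\Omega$. Its terms can be given any prescribed increasing indices.

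Indeed, non-extendability is invariant and hence definable. If (2.2) failed, compactness and Ramsey's theorem would give an infinite indiscernible sequence with no extendable subsequence of length $n$.

### Monadic NIP

Let $M\prec N$ be small models with $N$ being $|M|^+$-saturated. For $B\supseteq M$, say that $x$ is *f.s. over $B$* if $\mathrm{tp}(x/B)$ is finitely satisfiable in $M$. Such a type extends to a global type finitely satisfiable in $M$, which is $M$-invariant. The following hold in any theory [BL1, §2].

* *Non-splitting.* If $x$ is f.s. over $B$ and $y\equiv_My'$ are tuples from $B$, then $y\equiv_{Mx}y'$.
* *Transitivity.* If $y$ is f.s. over $B$ and $x$ is f.s. over $By$, then $xy$ is f.s. over $B$.
* *Stationarity.* If $x,x'$ are f.s. over $B\supseteq N$ and $x\equiv_Nx'$, then $x\equiv_Bx'$.
* For every infinite indiscernible sequence $(a_t)$ there are such $M,N$ and a global type $p$, finitely satisfiable in $M$, with $a_t\models p|Na_{<t}$. That is, $(a_t)$ is a Morley sequence of $p$ over $N$.

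**Fact** ([BL1, Theorem 1.1, corrected version]; see also [BL2, §2]). *A monadically NIP theory has the following two properties.*

* *Dichotomy. If $x$ is f.s. over $B$ and $b$ is a single element, then $x$ is f.s. over $Bb$ or $xb$ is f.s. over $B$.*
* *Triviality. An indiscernible sequence without endpoints that is indiscernible over each element of a set $B$ is indiscernible over $B$.*

*If the theory is not monadically NIP, there are a formula $\varphi$, tuples $a_i,b_j$ and elements $u_{ij}$ $(i,j\in\mathbb Q)$ such that $\varphi(a_i,b_j,u_{i'j'})$ holds exactly when $(i,j)=(i',j')$.*

We also use the following facts about NIP theories [S1, Chapter 2]. On an infinite indiscernible set, each formula holds finitely or cofinitely often, which defines the *average type* of the set. If an infinite Morley sequence of an invariant type $p$ is an indiscernible set, then $p$ is *generically stable*. In that case $p$ is the average of each of its infinite Morley sequences, and $p\otimes q=q\otimes p$ for every invariant type $q$.

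**Convention.** In §§3–7, fix a monadically NIP oligomorphic group $G_*$, and let $G$ be any closed overgroup. Its structure is a reduct, so $G$ is monadically NIP. All constants depend only on $G_*$ and the stated numerical parameters. This is possible because the bounds in (2.2), and bounds on the numbers of types, strong types and definable relations over sets of a given size, pass from $G_*$ to $G$.

## 3. The splitting theorem

Let $e$ be finite. An $e$-definable equivalence relation on $\Omega$ is *free over $e$* if the following holds for every finite $d\supseteq e$. Whenever tuples $x_1,\dots,x_q$ lie in $q$ distinct classes, tuples $x_1',\dots,x_q'$ lie in $q$ distinct classes, and $x_i\approx_dx_i'$ for all $i$, we have
$$x_1\cdots x_q\approx_dx_1'\cdots x_q'.$$

**Theorem 3.1.** *For each $r\ge1$ there is $\nu(r)$ with the following property. Every $A\subseteq\Omega$ with $|A|\ge\nu(r)$ contains sets $c\subseteq e$, with $|c|\le15$ and $|e|\le r+14$, and points $u_1,\dots,u_r\notin e$ lying in distinct classes of an equivalence relation $E$ such that:*

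**(a)** *$E$ is free over $e$.*

**(b)** *If tuples $x,x'$ lie in classes $Z,Z'$, with $x\equiv_ex'$ and $x\approx_cx'$, then they have the same type over $\Omega\setminus(Z\cup Z')$.*

**(c)** *Either $G_e$ preserves every class, or $e=c$ and, for every finite $d\supseteq c$, each class disjoint from $d$ has an infinite $G_d$-orbit.*

By (2.2), we may assume that $2r+14$ distinct points of $A$ belong to an indiscernible sequence $I=(a_t)_{t\in\mathbb Q}$, at indices of our choice. Choose $M,N,p$ as in §2. For $a\models p|N$, define its *cone* and the complement of the cone:
$$C(a)=\{b\in\mathbb U:a\not\models p|Nb\},\qquad Y(a)=\mathbb U\setminus C(a).$$
Thus $a\in C(a)$ and $N\subseteq Y(a)$. The first lemma is a version of [BL1, Lemma 3.3].

**Lemma 3.2.** *We have $a\models p|Y(a)$, and every tuple from $C(a)$ is f.s. over $Y(a)$. If $a'\in C(a)$ realizes $p|N$, then $C(a')\subseteq C(a)$.*

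*Proof.* Suppose $a\models p|Ny$ and $b\in Y(a)$. If $a$ is f.s. over $Nyb$, stationarity gives $a\models p|Nyb$. Otherwise $ab$ is f.s. over $Ny$. Take $a^*\models p|Nyb$. Then $a^*b$ is f.s. over $Ny$ by transitivity, and $a^*b\equiv_Nab$. Stationarity again gives $a\models p|Nyb$. By induction, $a\models p|Y(a)$.

Suppose $ax$ is f.s. over $Ny$ and $b\in C(a)$. Since $a$ is not f.s. over $Nb$, the dichotomy shows that $axb$ is f.s. over $Ny$. Induction gives the second assertion. In particular $a'$ is f.s. over $Y(a)$, so $Y(a)\subseteq Y(a')$. ∎

Put $C_t=C(a_t)$. For $s<t$ we have $a_s\notin C_t$. By indiscernibility over $N$, either $a_t\in C_s$ for all $s<t$, or this holds for no $s<t$.

### The linear case: $a_t\in C_s$ for $s<t$

The cones are decreasing. Define the *slab* $S[s,t)=C_s\setminus C_t$. It misses $N$ and contains $a_u$ for $s\le u<t$.

**(L1)** *Tuples $x\equiv_Nx'$ in $S[s,t)$ have the same type over its complement.*

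They have the same type over $Y(a_s)$ by stationarity. Tuples from $C_t$ are f.s. over $Y(a_s)\cup S[s,t)$, so non-splitting finishes the proof.

**(L2)** *If $b\in S[s,t)$, then $a_s\not\equiv_{Nb}a_t$.*

This holds because $a_t$ realizes $p|Nb$ and $a_s$ does not.

**(L3)** *Let $H$ be a sequence without endpoints having the same type as a subsequence of $I$. If a cofinal and coinitial subsequence $H_0$ is indiscernible over $B$, then so is $H$.*

We may assume $H\subseteq I$. For $b\in B$, triviality makes $H_0$ indiscernible over $Nb$. By (L2), $b$ lies in no slab with both endpoints in $H_0$. Any two increasing tuples from $H$ lie in one such slab, so $H$ is indiscernible over $b$ by (L1). Now apply triviality again.

**Lemma 3.3.** *The slab $S[s,t)$ is definable over $a_s,a_t$, any six terms before $a_s$, and any seven terms after $a_t$.*

*Proof.* After reindexing, it suffices to show that every automorphism $\sigma$ fixing $a_{-6},a_{-5},\dots,a_8$ preserves $S[0,1)$. We first prove that
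$$\sigma N\cap S[0,3)=\varnothing.\tag{3.1}$$

Consider the six disjoint slabs $S[i,i+2)$ with $i\in\{-6,-4,-2,3,5,7\}$. Choose infinite subsequences $J^-$ of $(\sigma a_n)_{n<-6}$ and $J^+$ of $(\sigma a_n)_{n>8}$, with $n\in\mathbb Z$, each meeting at most one of these slabs. There are then $i\in\{-6,-4,-2\}$ and $j\in\{3,5,7\}$ whose slabs miss $J^-J^+$. Put
$$H=(a_t:t\in(i,i+2)\cup(j,j+2)).$$

By (L1), each increasing pair $(a_s,a_t)$ from $H$ has the same type over $J^-J^+$ as one of $(a_i,a_{i+1})$, $(a_i,a_j)$, $(a_j,a_{j+1})$. These pairs are fixed by $\sigma$. Hence the concatenation $J^-,a_s,a_t,J^+$ has the same type as a subsequence of $\sigma I$. By (L3) it is indiscernible over $\sigma N$, and so $a_t\models\sigma p|(\sigma N)a_s$.

Lemma 3.2, applied to $\sigma p$, now shows that $H$ is a Morley sequence over $\sigma N$. Thus $H$ is indiscernible over both $N$ and $\sigma N$, and by triviality over their union. Applying (L2) to $a_{i+1},a_{j+1}$ gives (3.1).

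Let $n\in\{0,1\}$ and $b\in\sigma S[n,n+1)$. By (L2), $a_n\not\equiv_{(\sigma N)b}a_{n+1}$. By (L1) and (3.1), this forces $b\in S[n,n+2)$. Hence
$$\sigma S[n,n+1)\subseteq S[n,n+2),$$
and the same holds for $\sigma^{-1}$. If some $b\in S[0,1)$ had $\sigma b\in S[1,2)$, we would get $b\in\sigma^{-1}S[1,2)\subseteq S[1,3)$, which is absurd. So $\sigma S[0,1)\subseteq S[0,1)$, and equality follows by symmetry. ∎

*Proof of Theorem 3.1 in the linear case.* Put $c=\{a_{-6},\dots,a_8\}$ and $S=S[0,1)$. Choose $0=t_0<\dots<t_r=1$, and let $e$ consist of $c$ and the $a_{t_i}$. Let the classes of $E$ be the slabs $S[t_{i-1},t_i)$ and the complement of $S$. By Lemma 3.3 each class is $e$-definable, which gives (c). Take $u_i$ to be a term of $I$ with index in $(t_{i-1},t_i)$.

Equality of types over $\mathbb U\setminus S$ is a $c$-invariant, hence $c$-definable, equivalence relation on $S^n$. By (L1) it has at most $2^{|N|}$ classes, so by compactness it has finitely many. Thus $x\approx_cx'$ implies $x\equiv_Nx'$ for tuples in $S$. By (L1), if these tuples lie in a slab $Z\subseteq S$, they have the same type over the complement of $Z$.

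This proves (b) for the slab classes. Taking $Z=S$ shows that $g^S\in G$ for $g\in G_c^\circ$. Hence $g^{\Omega\setminus S}\in G$, which proves (b) for the remaining class.

Finally let $d\supseteq e$. By (b) and (2.1), $g^Z\in G_d^\circ$ for each $g\in G_d^\circ$ and each class $Z$. Multiplying such elements, one for each class, proves (a). ∎

### The symmetric case: $a_t\notin C_s$ for $s\ne t$

By Lemma 3.2, $I$ is a Morley sequence in every order, so $p$ is generically stable. For realizations $a,a'$ of $p|N$,
$$a'\notin C(a)\ \Longrightarrow\ C(a)\cap C(a')=\varnothing.\tag{3.2}$$
Indeed, any $b\in C(a)$ is f.s. over $Na'$. Since $p$ commutes with invariant types, $a'\models p|Nb$.

**Lemma 3.4.** *The type $p$ is invariant over $c=\{a_0,a_1,a_2\}$.*

*Proof.* Let $\sigma$ fix $c$ pointwise. By (3.2), some infinite $J\subseteq\sigma(I\setminus c)$ misses two of $C_0,C_1,C_2$, say $C_1$ and $C_2$. By Lemma 3.2, $(a_1,a_2)$ is a Morley sequence of $p$ over $NJ$. Let $H=(x_n)_{n\ge1}$ be an infinite one. Since $J\cup\{a_1,a_2\}\subseteq\sigma I$, each $J\cup\{x_i,x_j\}$ is an indiscernible set.

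By triviality, applied to its orderings without endpoints, $J\cup\{x_n\}$ is an indiscernible set over $x_1\cdots x_{n-1}$. So in any tuple from $J\cup\{x_1,\dots,x_n\}$ we can replace $x_n$ by an unused element of $J$ without changing the type. By induction, $J\cup H$ is an indiscernible set. Its average is both $\sigma p$ and $p$. ∎

*Proof of Theorem 3.1 in the symmetric case.* Enlarge $N$ to contain $c$. Lemma 3.2 and (3.2) hold for the new $N$. For $a\models p|N$ we claim that
$$C(a)=\{b:a\not\models p|cb\}.\tag{3.3}$$
One inclusion is clear. For the other, suppose $a\models p|cb$, and take an infinite Morley sequence $J$ over $Nab$. Then $J\cup\{a\}$ is an indiscernible set over $N$ and over $b$. By triviality it is indiscernible over $Nb$, so $a\models p|Nb$.

Use (3.3) to define $C(a)$ for all $a\models p|c$. Conjugating over $c$ shows that $a\models p|(\mathbb U\setminus C(a))$ and that (3.2) still holds.

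*Cones are equal or disjoint.* Write $a\sim a'$ if their cones meet. By (3.2), this is equivalent to $a'\in C(a)$. It is transitive, because $a\sim a''\sim a'$ gives $a''\in C(a)\cap C(a')$. Suppose $a\sim a'$ and $b\in C(a')\setminus C(a)$. Take $\tilde a\models p|cba$, and choose $\tilde a'$ with $\tilde a\tilde a'\equiv_{cb}aa'$. Then $b\in C(a')\cap C(\tilde a')$, so $a\sim a'\sim\tilde a'\sim\tilde a$. This contradicts the choice of $\tilde a$.

Put $e=c$. Let the classes of $E$ be the cones and the complement $Z_0$ of their union, which contains $c$. The terms of $I\setminus c$ lie in distinct cones and supply the $u_i$.

Representatives of distinct cones missing a finite set $d\supseteq c$ form a Morley sequence over $d$. Therefore the cones missing $d$ form one infinite orbit over $d$, which proves (c). Also, any small family of them can be moved off any given small model containing $d$, by an automorphism fixing $d$.

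For $n$-tuples $x,x'$ lying in cones $Z,Z'$, write $x\simeq x'$ if they have the same type over $\mathbb U\setminus(Z\cup Z')$. When both cones miss $N$, this is equivalent to $x\equiv_Nx'$, by Lemma 3.2 and stationarity. Since any small family of cones can be moved off $N$, the relation $\simeq$ is an equivalence relation with at most $2^{|N|}$ classes. It is $c$-definable, so it has finitely many. Hence $x\approx_cx'$ implies $x\simeq x'$. This in turn implies $x\approx_dx'$ for every finite $d$ missing $Z\cup Z'$, because some model containing $d$ misses $Z\cup Z'$.

We deduce the following.

**(3.4)** If $x_1,\dots,x_q$ lie in distinct cones missing $d$, so do $x_1',\dots,x_q'$, and $x_i\approx_cx_i'$ for all $i$, then $x_1\cdots x_q\approx_dx_1'\cdots x_q'$.

To see this, note that the $G_c^\circ$-orbits on cones are infinite, since they are finite in number and permuted transitively by $G_c$. So we can choose $x_i''\approx_cx_i$ in new, distinct cones missing $d$. Now replace the $x_i$, and likewise the $x_i'$, by the $x_i''$ one at a time.

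Given finite $d\supseteq c$, partition $\Omega$ into finitely many $G_d$-invariant sets $X$: the individual cones meeting $d$, the union of all other cones, and $Z_0$. Let $g\in G_d^\circ$. For $X\ne Z_0$, applying (3.4) over finite subsets of $\Omega\setminus X$ shows that $g^X\in G$. Dividing $g$ by these elements gives $g^{Z_0}\in G$. By (2.1), all the $g^X$ lie in $G_d^\circ$.

Given tuples as in the definition of freeness, for each $X$ there is $g_X\in G_d^\circ$ sending those $x_i$ that lie in $X$ to the corresponding $x_i'$. For the union of cones this is (3.4). The product of the $(g_X)^X$ proves (a). Since $e=c$, (b) follows from (a). ∎

## 4. The exponential bound

**Lemma 4.1.** *There are $\delta>0$ and $n_0$ such that every finite $A$ with $|A|\ge n_0$ has a subset $e$ of size $16$ and a relation free over $e$ whose classes each contain at most $(1-\delta)|A|$ points of $A$.*

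*Proof.* Let $n=|A|$. Freeness persists when $e$ is enlarged. So every $\nu(2)$-subset of $A$ contains an $18$-set $e\cup\{u,v\}$ such that some relation free over $e$ separates $u$ from $v$. There are therefore at least $\binom n{18}/\binom{\nu(2)}{18}$ such $18$-sets.

There are $\binom n{16}$ choices of $e$, and boundedly many $e$-definable equivalence relations for each. Hence one such relation separates at least $\delta n^2$ unordered pairs, for a constant $\delta>0$. A class with more than $(1-\delta)n$ points would leave fewer separated pairs. ∎

A *piece* is a pair $(d,P)$ where $d$ is finite, $P\subseteq\Omega\setminus d$ is $G_d^\circ$-invariant, and $g^P\in G$ for all $g\in G_d^\circ$.

**Lemma 4.2.**

1. *If $(d,P)$ is a piece, $D$ is finite, and $x\approx_{d\cup(D\cap P)}x'$ are tuples in $P$, then $x\approx_{dD}x'$.*
2. *If $Z$ is a class of a relation free over $e$ and $z\in Z$, then $(ez,Z\setminus ez)$ is a piece.*
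3. *If $(d,P)$ and $(d',P')$ are pieces, so is $(d'\cup(d\cap P'),P\cap P')$.*

*Proof.* For $g\in G^\circ_{d\cup(D\cap P)}$, (2.1) gives $g^P\in G^\circ_{dD}$. This proves (1). In (2), freeness shows that $g^Z$ preserves all orbits on tuples when $g\in G_{ez}^\circ$. In (3), let $g\in G^\circ_{d'\cup(d\cap P')}$. As in (1), $g^{P'}\in G_d^\circ$. Hence $g$ preserves $P\cap P'$, and $g^{P\cap P'}=(g^{P'})^P\in G$. ∎

Fix any integer $K\ge\max(n_0,17/\delta)$. For each $d$ with $|d|\le K$, choose a relation $E_d$ free over some $e\subseteq d$ as follows. If $|d|<K$, take $e=d$ and the relation with one class. If $|d|=K$, apply Lemma 4.1 to $d$. For a point $z$ with $E_d$-class $Z$, put
$$d_z=e\cup(d\cap Z)\cup\{z\}.$$
In both cases $|d_z|\le K$.

*Proof of Theorem A(1).* Let $L$ bound the number of strong $1$-types over sets of size at most $K$. Let $t_n\le(4L)^n$ be the number of plane rooted forests with $n$ vertices labelled from $\{1,\dots,L\}$. Then $t_0=1$ and
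$$t_n=\sum_{q\ge1}\ \sum_{\substack{n_1+\dots+n_q=n\\ n_i\ge1}}\ \prod_{i=1}^qL\,t_{n_i-1}.$$
We show by induction on $n$ that, for $|d|\le K$, the group $G_d^\circ$ has at most $t_n$ orbits on $n$-subsets of $\Omega\setminus d$.

First consider $m$-subsets, $1\le m\le n$, that lie in a single $E_d$-class. Up to $G_d^\circ$, such a set contains one of at most $L$ fixed points $z$. Its other points form an $(m-1)$-subset of $Z\setminus d_z$. By Lemma 4.2(1,2), two such subsets in the same $G^\circ_{d_z}$-orbit are in the same $G^\circ_{dz}$-orbit. So these $m$-sets form at most $Lt_{m-1}$ orbits.

By freeness, the orbit of an arbitrary $n$-set is determined by the orbits of its nonempty intersections with the classes. This gives the bound $t_n$. Taking $d=\varnothing$ yields $f_n(G)\le(4L)^n$. ∎

## 5. The index of $G_d^\circ$ is finite

Theorems B and C require us to pass from strong types back to types.

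**Theorem 5.1.** *For each $l$, the index $|G_d:G_d^\circ|$ is finite and bounded for $|d|\le l$.*

Take $K\ge l$, and call a piece $(d,P)$ a *$K$-piece* if $|d|\le K$. Let $G_d^k$ be the subgroup of $G_d$ fixing all strong types over $d$ of tuples of length at most $k$. Its index is bounded in terms of $k$ and $|d|$, and it decreases as $k$ or $d$ grows. It suffices to find a constant $k$ with $G_d^k=G_d^\circ$ for $|d|\le K$.

Given $k$ and a bound on $|d'|$, there is $k'$ such that
$$G_d^{k'}\subseteq G_d^\circ\,G_{d'}^k\qquad\text{for } d\subseteq d'.\tag{5.1}$$
Indeed, let $w$ list $d'$ and representatives of all strong types over $d'$ of length at most $k$, and let $k'$ bound the length of $w$. Each element of $G_d^{k'}$ agrees on $w$ with an element of $G_d^\circ$, and $G_w\le G_{d'}^k$.

**Lemma 5.2.** *For all $m,k$ there is $k'$ with the following property. Let $(d_0,P_0)$ be a $K$-piece, let $D\supseteq d_0$ have size at most $m$, and let $A\subseteq P_0$ be finite. Suppose that $G_D^{k'}$ moves the strong type of $A$ over $D$. Then there is a $K$-piece $(d,P)$ with $P\subseteq P_0$ such that $G_D^\circ\cap G_{Dd}^k$ moves the strong type of $A\cap P$ over $Dd$.*

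*Proof.* By (5.1), choose $k''\ge k$ and then $k'\ge k$ such that, for all $|d|\le K$ and all $z$,
$$G_{Dd}^{k''}\subseteq G_{Dd}^\circ G_{Ddz}^k,\qquad G_D^{k'}\subseteq G_D^\circ G_{Dd}^{k''}.$$
Suppose the conclusion fails. We prove the following by induction on $|A\cap P|$: for every $K$-piece $(d,P)$ with $P\subseteq P_0$, each $g\in G_D^{k'}\cap G_{Dd}^k$ fixes the strong type of $A\cap P$ over $Dd$. For $(d_0,P_0)$ this contradicts the hypothesis.

Write $g=hg'$ with $h\in G_D^\circ$ and $g'\in G_{Dd}^{k''}$. Then $h\in G_D^\circ\cap G_{Dd}^k$, so $h$ fixes the strong type in question. It remains to treat $g'$. By freeness, it suffices to show that $g'$ fixes the strong type over $Dd$ of $A\cap P\cap Z$, for each $E_d$-class $Z$ meeting $A\cap P$.

Choose $z\in A\cap P\cap Z$ and put $P_z=(P\cap Z)\setminus\{z\}$. By Lemma 4.2(2,3), $(d_z,P_z)$ is a $K$-piece. Write $g'=h'g''$ with $h'\in G_{Dd}^\circ$ and $g''\in G_{Ddz}^k$. Then $g''\in G_D^{k'}\cap G_{Dd_z}^k$. By induction, $g''$ fixes the strong type of $A\cap P_z$ over $Dd_z$. By Lemma 4.2(1), applied to the piece $(ez,Z\setminus ez)$, it fixes the strong type of $A\cap P_z$ over $Ddz$. Since $g''$ also fixes $z$, and $h'\in G_{Dd}^\circ$, the assertion for $g'$ follows. ∎

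*Proof of Theorem 5.1.* We will choose a constant $R$, and then a constant $k_R$. Define $k_{R-1},\dots,k_1$ successively by Lemma 5.2, with $m=RK$.

Suppose $G_{d_1}^{k_1}\ne G_{d_1}^\circ$ for some $|d_1|\le K$. Start with $P_1=\Omega\setminus d_1$ and apply Lemma 5.2 repeatedly, passing to a minimal subset at each step. Writing $D_j=d_1\cdots d_j$, we obtain:

* $K$-pieces $(d_j,P_j)$ with $P_1\supseteq\dots\supseteq P_R$;
* elements $g_j\in G_{D_j}^{k_j}$, with $g_j\in G_{D_{j-1}}^\circ$ for $j>1$;
* finite sets $A_1\supseteq\dots\supseteq A_R$, where $A_j\subseteq P_j$ is minimal under inclusion subject to $g_jA_j\not\approx_{D_j}A_j$.

In particular, $|A_R|>k_R$ and $D_j\cap P_j=\varnothing$.

*Step 1: an empty layer.* Code each piece $(d_j,P_j)$ by a tuple listing $d_j$ and representatives of the $G^\circ_{d_j}$-orbits in $P_j$. These codes have length at most $K+L$. Choose $R$ by the pigeonhole principle and (2.2), so that three pieces, with indices $i<j<j'$, have codes of the same shape forming the terms $w_0,w_1,w_2$ of an indiscernible sequence $(w_t)_{t\in\mathbb Q}$.

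Let $(b_t,Q_t)$ be the piece coded by $w_t$. The sets $Q_t$ are decreasing. Since $A_j$ is finite, there are $1<s<t<2$ with
$$A_j\cap Q_s=A_j\cap Q_t=:B.$$
Note that $A_R\subseteq B$. We claim that, for tuples $x,x'$ in $Q_t$,
$$x\approx_{d_i}x'\ \Longrightarrow\ x\approx_{D_j\cup(A_j\setminus B)}x'.\tag{5.2}$$

The sequence $(b_u)_{u<t}$ is indiscernible over $b_t$, so some $h\in G_{b_t}^\circ$ sends $b_0=d_i$ to $b_s$. Both tuples lie outside $Q_t$. Hence $(h^{Q_t})^{-1}h$ sends $b_0$ to $b_s$ and fixes $Q_t$ pointwise. So $x\approx_{b_0}x'$ implies $x\approx_{b_s}x'$. As $D_j\cup(A_j\setminus B)$ misses $Q_s$, Lemma 4.2(1) gives (5.2).

*Step 2: contradicting minimality.* Let $r$ exceed $K+L$ plus the largest number of strong $1$-types over a set of size at most $RK+15$. Take $k_R=\nu(r)$, and apply Theorem 3.1 to $B$ to obtain $c,e,E$. Among its $r$ distinguished points there are two, $u$ and $u'$, whose classes miss $w_t$ and which satisfy $u\approx_{cD_j}u'$.

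By minimality of $A_j$, some $g\in G_{D_j}^\circ g_j$ fixes $A_j\setminus\{u\}$ pointwise. Then $g\in G_{d_i}^\circ$ and $gA_j\not\approx_{D_j}A_j$. Since $g$ fixes $e$, $D_j$ and $u'$, we have $gu\approx_{cD_j}u$.

Suppose $gu$ and $u$ are in the same class. By Theorem 3.1(b), $gu\equiv_{w_t}u$, so $gB\subseteq Q_t$. Since $gB\approx_{d_i}B$, (5.2) gives $gA_j\approx_{D_j}A_j$, a contradiction.

Suppose they are in different classes. Then $e=c$ by Theorem 3.1(c). Neither class is preserved by $g$, so neither meets $A_j\setminus\{u\}$. Freeness gives $gA_j\approx_{cD_j}A_j$, again a contradiction. ∎

## 6. Proof of Theorem C

A group of at most exponential growth is monadically NIP, by [BL1] or §8. Let $\gamma$ bound $|G_c:G_c^\circ|$ for $|c|\le15$, and put $k=\nu(\gamma+2)$.

### Homogeneity

Let $\phi:A\to\Omega$ be an injection, where $A$ is finite and $|A|\ge k$. Suppose every proper restriction of $\phi$ extends to an element of $G$. We show that $\phi$ does too.

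Apply Theorem 3.1 to $A$ with $r=\gamma+2$. We may assume that $\phi$ fixes $e$ pointwise. Since $r\ge3$, $\phi$ preserves types of pairs over $e$, so it preserves $E$ and its negation.

Choose $g_i\in G_e$ agreeing with $\phi$ off $u_i$. Two of these, say $g_1$ and $g_2$, lie in the same coset of $G_c^\circ$. Let $y$ be the intersection of $A$ with the class of $u_1$. Then
$$\phi y=g_2y\approx_cg_1y,\qquad \phi y\equiv_eg_1y.$$
The set $\phi(A\setminus y)=g_1(A\setminus y)$ misses the classes of both $\phi y$ and $g_1y$. By Theorem 3.1(b), the tuples $\phi A$ and $g_1A$ have the same type, as required.

By induction, the orbit of any tuple is determined by the orbits of its subtuples of length at most $k$. So $\Omega$, equipped with the orbits on tuples of length at most $k$, is a homogeneous structure in a finite language with automorphism group $G$.

### Overgroups

The number $k$ depends only on $G_*$. Every closed overgroup of $G_*$ is therefore determined by its orbits on $\Omega^k$. These are unions of the finitely many $G_*$-orbits, so there are finitely many closed overgroups.

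### Finite boundedness

Let $r=\gamma+k+1$. Let $A$ be a finite structure in the above language, with $|A|>\nu(r)$, all of whose proper substructures embed in $\Omega$. It suffices to show that $A$ embeds.

Identify a substructure of size $\nu(r)$ with a subset of $\Omega$, and apply Theorem 3.1 to it. From now on, all embeddings fix $e$ pointwise. By homogeneity, two embeddings of the same substructure differ by an element of $G_e$, and an embedding extends to any larger proper substructure. Hence $E$ pulls back to an equivalence relation on $A$ that all embeddings respect. Let $A_j$ be the class of $u_j$, and put $B_j=e\cup A_1\cup\dots\cup A_j$.

For $0\le j\le\gamma$, consider the pointwise stabilizer of an embedded copy of $B_j$. Let $\mu_j$ be the order of its image in $G_c/G_c^\circ$. This does not depend on the copy, and $\gamma\ge\mu_0\ge\dots\ge\mu_\gamma\ge1$. Fix $i$ with $\mu_{i-1}=\mu_i$.

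Choose embeddings $\phi$ of $A\setminus\{u_i\}$ and $\psi$ of $B_i$ that agree on their common domain. We can arrange that the class of $\psi(u_i)$ misses $\phi(A\setminus A_i)$:

* If $A_i\ne\{u_i\}$, this is automatic.
* If $G_e$ preserves every class, it follows by embedding $e\cup\{u_i,a\}$ for each $a\notin A_i$.
* Otherwise, use Theorem 3.1(c) to move that class while fixing $\psi(B_i\setminus\{u_i\})$.

We claim that $\phi\cup\psi$ is an embedding. Let $S\subseteq A$ have size at most $k$. Since $B_i\cup S$ omits some $u_j$, it has an embedding $\chi$ agreeing with $\phi$ off $u_i$. On $B_i$ we have $\chi=g\psi$ for some $g\in G_{\psi B_{i-1}}$. Because $\mu_{i-1}=\mu_i$, we have $g\in G_c^\circ G_{\psi B_i}$. So $\chi A_i\approx_c\psi A_i$, and also $\chi A_i\equiv_e\psi A_i$. By Theorem 3.1(b), these tuples have the same type over $\phi(S\setminus A_i)$. Thus $\phi\cup\psi$ is an embedding on $S$, and hence on $A$. ∎

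## 7. Proof of Theorem B

If $G$ is not monadically NIP, the limit is infinite by [BL1] or §8. So assume that it is, and put $h(n)=\log f_n(G)$. This function is nondecreasing [C1, §3.1], and $h(n)=O(n)$ by Theorem A(1).

**Lemma 7.1.** *For every $\varepsilon>0$ there is $l$ with the following property. For all large $n$ and all $m\ge2\varepsilon n$, we can write $n=n_1+\dots+n_q$, with $n_i\le m$ for all $i$ and $n_i>m-\varepsilon n$ for $i<q$, so that*
$$h(n)\le\sum_{i=1}^qh(n_i+l)+O_\varepsilon(\log n).$$

*Proof.* Let $|A|=n$. We first find a relation, free over a set $d$ of bounded size, whose classes each contain at most $\varepsilon n$ points of $A$.

Start with one class and $d=\varnothing$. If a class $Z$ is too large, apply Lemma 4.1 to $A\cap Z$, obtaining a relation $E'$ free over $e$. Add $e$ and a point of $Z$ to $d$, and subdivide $Z$ by $E'$. Since $Z$ is now $d$-definable, the result is free over $d$: first use freeness of $E'$ inside $Z$, then freeness of the old relation. Treat all large classes in rounds. Each round involves at most $1/\varepsilon$ classes and shrinks them by a factor $1-\delta$. So the process ends with $|d|\le l=l(\varepsilon)$.

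Group the classes greedily to divide $A$ into $q\le1/\varepsilon+1$ parts whose sizes $n_i$ are as stated. By freeness, the $G_d^\circ$-orbit of $A$ is determined by those of its parts. The number of $G_d^\circ$-orbits on $a$-sets $X$ is at most
$$|G_d:G_d^\circ|\cdot2^l(a+l)^lf_{a+l},$$
as one sees by marking $d$ and $X\cap d$ inside $X\cup d$. The index is bounded by Theorem 5.1. Up to $G$, there are boundedly many choices of $d$ and the relation. There are polynomially many size vectors, and we take the one contributing most. ∎

Let $\lambda=\liminf h(n)/n$ and fix $\alpha>\lambda$. It suffices to prove that, for all large $n$,
$$h(n)\le\alpha n-\sqrt n.\tag{7.1}$$

*The inequality holds on arbitrarily late intervals $[T,4T]$.* Choose $0<\eta<1/2$ with
$$\alpha':=(\lambda+\eta)\big((1-\eta)^{-1}+\eta\big)<\alpha.$$
Take a large $m_0$ with $h(m_0)\le(\lambda+\eta)m_0$, and put $T=m_0/\eta$. For $n\in[T,4T]$, apply Lemma 7.1 with $\varepsilon=\eta^2/8$ and $m=m_0-l$. Then $m-\varepsilon n\ge(1-\eta)m_0$, so $q\le n/((1-\eta)m_0)+1$. Hence
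$$h(n)\le q\,h(m_0)+O_\eta(\log n)\le\alpha'n+O_\eta(\log n).$$
This gives (7.1) on $[T,4T]$ when $m_0$ is large.

*The inequality propagates.* For $n>4T$, apply Lemma 7.1 with $\varepsilon=1/8$ and $m=3n/4$. Then $q=2$, with $5n/8<n_1\le3n/4$ and $n_2\ge n/4$. Both $n_i+l$ lie in $[T,n)$, and $\sqrt{n_1}+\sqrt{n_2}\ge\frac54\sqrt n$. By induction,
$$h(n)\le\alpha(n+2l)-\tfrac54\sqrt n+O(\log n)\le\alpha n-\sqrt n,$$
provided $T$ is large enough. ∎

## 8. The lower bound and partial rectangles

*Proof of Theorem A(2).* By the last part of the Fact in §2, there is $k$ such that, for every $v$, some set $D$ of size at most $kv$ has at least $v^2$ distinct $1$-types over it. Take $v=\lfloor n/\log n\rfloor$.

Choose $n-|D|$ orbits of $G_D$ on $\Omega\setminus D$, and add one point from each to $D$. Different choices of orbits give $G_D$-inequivalent $n$-sets. Each $G$-orbit on $n$-sets contains at most $n^{|D|}$ orbits of $G_D$ on sets containing $D$. Therefore, for large $n$,
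$$f_n\ge n^{-kv}\Big(\frac{v^2-kv}{n}\Big)^{n-kv}\ge e^{-2kn}\Big(\frac n{2\log^2n}\Big)^n.\qquad∎$$

*The estimate for $\rho_n$.* In the product action on $\omega\times\omega$, fixing $v$ diagonal points fixes $v^2$ points. So the lower bound just proved applies to $\rho_n$.

For the upper bound, consider a bipartite graph with $n$ edges and $v\le2n$ vertices, none isolated. A maximal spanning forest has at least $v/2$ edges. There are at most $8^v$ possibilities for this two-coloured forest up to isomorphism. The remaining $j\le n-v/2$ edges can be chosen in at most
$$v^{2j}/j!\le e^n(v^2/n)^j$$
ways. Write $v=xn/\log n$, $X=\max(x,1)$ and $b=n/\log^2n$. For large $n$ we have $b\ge\sqrt n$, so
$$(v^2/n)^j\le X^{2n}b^{\,n-v/2}\le b^n\big(X^2e^{-x/4}\big)^n.$$
The quantity $X^2e^{-x/4}$ is bounded for $x\ge0$. Summing over $v$ and $j$ gives $\rho_n\le b^ne^{O(n)}$. This completes the proof of Theorem A. ∎

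## References

[BG] M. Bodirsky, P. A. Grzywaczyk, *Finite-on-top-of-temporal CSPs in fixed-point logic*, arXiv:2610.18287.

[Bo] B. Bodor, *Structures with not too fast unlabelled growth*, arXiv:2507.16985.

[Br] S. Braunfeld, *Monadic stability and growth rates of ω-categorical structures*, arXiv:1910.04380.

[BL1] S. Braunfeld, M. C. Laskowski, *Characterizations of monadic NIP*, arXiv:2104.12989 (version with corrigendum).

[BL2] S. Braunfeld, M. C. Laskowski, *Indiscernibles in monadically NIP theories*, arXiv:2409.05223.

[C1] P. J. Cameron, *Oligomorphic Permutation Groups*, Cambridge University Press, 1990.

[C2] P. J. Cameron, *Some counting problems related to permutation groups*, Discrete Math. 225 (2000).

[DMT] J. Duron, N. Mählmann, S. Toruńczyk, *Hereditary 2-WQO graph classes have bounded clique-width*, arXiv:2607.10939.

[FT] J. Falque, N. M. Thiéry, *The orbit algebra of an oligomorphic permutation group with polynomial profile is Cohen–Macaulay*, arXiv:1804.03489.

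[L] A. H. Lachlan, *ℵ₀-categorical tree-decomposable structures*, J. Symbolic Logic 57 (1992).

[M] H. D. Macpherson, *A survey of homogeneous structures*, Discrete Math. 311 (2011).

[MM] M. Maia, M. Méndez, *On the arithmetic product of combinatorial species*, arXiv:math/0503436.

[Sh] S. Shelah, *Monadic logic: Hanf numbers*, in Around Classification Theory of Models, Lecture Notes in Math. 1182, Springer, 1986.

[S1] P. Simon, *A Guide to NIP Theories*, Cambridge University Press, 2015.

[S2] P. Simon, *On ω-categorical structures with few finite substructures*, arXiv:1810.06531.

[T] S. Thomas, *Reducts of the random graph*, J. Symbolic Logic 56 (1991).
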